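# Contact type and supporting open books for every compact energy level of the restricted three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moreno and van Koert showed that the regularized spatial circular restricted three-body problem is a Reeb flow with an adapted supporting open book, for energies below and slightly above the first critical value. We extend this to the whole interval between the first and second critical values, for every mass ratio. The main step is to prove the contact condition there, in both the planar and the spatial problem. The range is sharp: the part of a regular spatial energy level that contains the collisions is of restricted contact type exactly when the energy is below the second critical value or is nonnegative. We also obtain a contact form on an explicit compact region, and hypersurfaces of section for all non-escaping spatial orbits, at every regular energy.

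## 1. Introduction

### Setting

Fix $\mu\in(0,1)$. Place masses $m_1=\mu$ and $m_2=1-\mu$ at $o_1=(\mu-1,0,0)$ and $o_2=(\mu,0,0)$. For $q=(x,y,z)$ put $r_j=|q-o_j|$ and
$$V=\frac{m_1}{r_1}+\frac{m_2}{r_2},\qquad F=\frac{m_1}{r_1^3}+\frac{m_2}{r_2^3},\qquad \Omega=V+\tfrac12(x^2+y^2).$$
The Hamiltonian is
$$H=\tfrac12|p|^2-V+p_1y-p_2x=\tfrac12|v|^2-\Omega,\qquad v=\dot q=(p_1+y,\;p_2-x,\;p_3).$$
We use $\lambda=p\cdot dq$, $\omega=d\lambda$ and $\iota_{X_H}\omega=-dH$. The critical values are $c_1<c_2\le c_3<c_4<0$, where $c_i=H(L_i)$. **Throughout, $c$ is a regular value.**

Moser regularization (§2) enlarges phase space to an exact symplectic manifold $M$, and $H^{-1}(c)$ to a smooth hypersurface $\Sigma_c\subset M$. A positive multiple of $X_H$ extends to a nowhere vanishing vector field $X$ on $\Sigma_c$. The planar problem is an invariant submanifold $B_c\subset\Sigma_c$ of codimension two.

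Let $Y_c$ be the union of the components of $\Sigma_c$ that contain collisions. The following facts are classical; see [FvK, MvK].

- For $c<c_2$, $Y_c$ is the union of the compact components of $\Sigma_c$.
- For $c_1<c<c_2$, $Y_c\cong S^*S^3\#S^*S^3$ and $Y_c\cap B_c\cong\mathbb RP^3\#\mathbb RP^3$.
- For $c>c_2$, $Y_c=\Sigma_c$ is connected and noncompact.

A set $A\subset\Sigma_c$ is of *contact type* if $\omega|_{\Sigma_c}$ has a primitive $\alpha$ near $A$ with $\alpha(X)>0$ on $A$. Then $\alpha$ is a contact form near $A$, with Reeb field $X/\alpha(X)$. This is the sign convention of [N]. The set is of *restricted contact type* if $\alpha$ can be taken to be the restriction of a primitive of $\omega$ on $M$.

A *Giroux form* for an open book is a contact form $\alpha$ that restricts to a positive contact form on the binding and whose differential is a positive symplectic form on the open pages.

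### Previous results

Albers, Frauenfelder, van Koert and Paternain [AFKP] proved that the compact planar components are of restricted contact type for $c<c_1+\epsilon(\mu)$, with an unspecified $\epsilon(\mu)>0$. They expected the contact condition to hold at all higher energies and left this open. Cho, Jung and Kim [CJK] proved the contact condition for the spatial problem in the same range.

Moreno and van Koert [MvK] constructed global hypersurfaces of section on $Y_c$ for $c<c_2$. For $c<c_1+\epsilon(\mu)$ they showed that these are the pages of a supporting open book, and they determined its type. For $c<c_1$ they showed that the return map is exact symplectic and extends smoothly to the boundary.

Recently Liu and Salomão [LS], in constructing finite energy foliations, obtained contact forms for the *planar* problem with *sufficiently small* $\mu$. Their result covers all $c\in(c_1,c_2)$, and a compact piece of the level for $c$ slightly above $c_2$.

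In the other direction, Nicholls [N] found spatial levels that are not of contact type, for small $\mu$ and energies between $-\sqrt2$ and $0$. He also noted that positive energy levels are of contact type.

### New results

All statements hold for every $\mu\in(0,1)$.

**Theorem 1 (the whole compact range).** *Let $c_1<c<c_2$ and $B=Y_c\cap B_c$.*

*(a) $Y_c$ is of restricted contact type. So is $B$, in the planar problem.*

*(b) The resulting contact form $\alpha$ is a Giroux form for an open book on $Y_c$ with binding $B$. Every page is a global hypersurface of section, and*
$$(Y_c,\ker\alpha)\cong\mathbf{OB}\big(\mathbb D^*S^2\,\natural\,\mathbb D^*S^2,\ \tau_1^2\circ\tau_2^2\big),\tag{1}$$
*where $\tau_1,\tau_2$ are the Dehn–Seidel twists along the two zero sections.*

*(c) The Reeb return time $T$ extends to a smooth positive function on the closed page. The return map extends to a diffeomorphism $f$ of the closed page, and $f^*\alpha-\alpha=dT$ there.*

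*(d) $B$ bounds a Liouville domain $W'$ in the regularized planar phase space. Forgetting the vertical coordinates maps one closed page homeomorphically onto $W'$. This map is a symplectomorphism between the interiors.*

**Theorem 2 (sharpness).** *$Y_c$ is of restricted contact type if and only if $c<c_2$ or $c\ge0$. For $c_4<c<0$ it is not of contact type at all.*

**Theorem 3 (all energies).** *Let $c$ be any regular value.*

*(a) The compact set $C_c=\Sigma_c\cap\{F\ge1\}$, collisions included, is of restricted contact type.*

*(b) There is a smooth map $\Theta:\Sigma_c\to\mathbb C$ with regular value $0$ and $\Theta^{-1}(0)=B_c$, such that $X(\arg\Theta)>0$ off $B_c$. Each nonplanar forward or backward half-orbit either satisfies $|q|\to\infty$ or crosses every level of $\arg\Theta$ infinitely often.*

The region $\{F\ge1\}$ contains the three collinear Lagrange points in its interior and the two triangular points on its boundary. Thus (a) covers all three necks.

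**Corollary 4.** *(a) For every $c\in(c_1,c_2)$, the regularized planar flow on $B$ has infinitely many simple periodic orbits.*

*(b) Let $\gamma_c\subset Y_c$ be a smooth family of periodic orbits of $X$, where $c$ ranges over an interval whose closure lies in $(c_1,c_2)$. Then the periods are bounded. That is, the family has no blue sky catastrophe.*

The proofs in [AFKP, CJK] use Liouville fields that are radial about each primary and glue them near $L_1$. The gluing forces the energy to be close to $c_1$. We use instead one linear Liouville field, adapted to the line through both primaries:
$$p_1\partial_{p_1}+y\,\partial_y+\tfrac12(z\,\partial_z+p_3\partial_{p_3}).$$
It is only weakly transverse to the energy level, and it is singular at collisions. A duality argument removes both defects.

Apart from standard facts, we use two outside results. The type of the open book just above $c_1$, from [MvK], is used only for (1). The theorems of [CHHL1, CHHL2] are used only for Corollary 4(a). We do not decide whether the noncompact levels with $c_2<c<c_4$ are of contact type in the unrestricted sense.

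## 2. Regularization

We recall Moser's construction [Mo]. Put $s=2/(1+|p|^2)$. Fix $j$, let $k$ be the other index, and write $u=q-o_j$. Define
$$\xi_0=1-s,\qquad \vec\xi=-sp,\qquad \eta_0=-p\cdot u,\qquad \vec\eta=u/s-(p\cdot u)p.$$
This identifies $T^*\mathbb R^3$ with the part $\{\xi_0<1\}$ of
$$T^*S^3=\{(\xi,\eta)\in\mathbb R^4\times\mathbb R^4:\ |\xi|=1,\ \xi\cdot\eta=0\}.$$
One has
$$u=\eta_0\vec\xi+s\vec\eta,\qquad r_j=s|\eta|,\qquad \lambda=\eta\cdot d\xi-d\eta_0.$$

For $j=1,2$, glue $U_j=\{s|\eta|<1/3\}\subset T^*S^3$ to $T^*\mathbb R^3$ along $\{r_j<1/3\}$. The result is $M$. The functions $q$, $s$, $\xi$ and the form $\lambda$ are smooth on $M$, and $\omega=d\lambda$ is symplectic.

Put $h=r_1r_2$ and $K_c=h(H-c)$. In $U_j$,
$$K_c=r_k\Big(|\eta|\big[1-\xi_1y+\xi_2x-s(\tfrac12+c+m_k/r_k)\big]-m_j\Big).$$
So $K_c$ is continuous on $M$. It is smooth away from the sets $\{\eta=0\}$, where it is negative. On the added fibre $\{s=0\}\subset U_j$ it equals $|\eta|-m_j$. Hence
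$$\Sigma_c:=K_c^{-1}(0)=H^{-1}(c)\cup S_1\cup S_2,\qquad S_j=\{s=0,\ |\eta|=m_j\}\subset U_j,$$
is a regular level.

Let $X$ be the Hamiltonian vector field of $K_c$ along $\Sigma_c$. On $H^{-1}(c)$ it equals $hX_H$. On the collision sphere $S_j$,
$$X\vec\xi=\vec\eta/m_j\ne0,\qquad X\eta_0=-m_j.\tag{2}$$
The first formula is the fibre derivative of $|\eta|-m_j$. The second follows by differentiating $\xi\cdot\eta=0$. In particular, collision times are isolated on every $X$-orbit.

On $\{H\le c\}$ we have $|v|^2\le2(\Omega+c)$. Thus $p$ is bounded over compact sets that avoid the primaries. Near $o_j$ we get $|p|=O(r_j^{-1/2})$, so $|\eta|$ is bounded. Therefore **$q$ is a proper map on $\{K_c\le0\}$**. In particular, $C_c$ is compact.

The reflection $\sigma:(z,p_3)\mapsto(-z,-p_3)$ extends to $M$, acting in $U_j$ by $(\xi_3,\eta_3)\mapsto(-\xi_3,-\eta_3)$. It preserves $\lambda$ and $K_c$. Its fixed set $M'$ is the regularized planar phase space, and $B_c=\Sigma_c\cap M'$.

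Along $B_c$, the field $X$ is tangent to $M'$ and is the Hamiltonian vector field of $K_c|_{M'}$. Also, $dK_c$ vanishes there on the $(-1)$-eigenspace of $d\sigma$. So $(z,p_3)$ away from collisions, and $(\xi_3,\eta_3)$ in $U_j$, are normal coordinates to $B_c$ in $\Sigma_c$.

## 3. The contact condition

Let
$$G=yp_2+\tfrac12zp_3.$$
Near $o_j$ we have $|y|,|z|\le r_j$ and $|p|=O(r_j^{-1/2})$ on $H^{-1}(c)$. So $G$ extends continuously to $\Sigma_c$, with value $0$ at collisions.

**Lemma 5.** *Along every solution of Hamilton's equations,*
$$p\cdot\dot q-\dot G=N:=\dot x^2+(F-1)y^2+\tfrac12(\dot z^2+Fz^2).\tag{3}$$

*Proof.* Both primaries lie on the $x$-axis, so $\partial_yV=-Fy$ and $\partial_zV=-Fz$. Hence $\dot p_2=-p_1-Fy$ and $\dot p_3=-Fz$. The horizontal terms on the left of (3) give
$$p_1\dot x-y\dot p_2=p_1(p_1+y)+p_1y+Fy^2=(p_1+y)^2+(F-1)y^2.$$
The vertical terms give $p_3^2-\frac12(p_3^2-Fz^2)=\frac12(\dot z^2+Fz^2)$. ∎

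**Lemma 6.** *Every compact component of $\Sigma_c$ lies in $\{F>1\}$.*

*Proof.* Suppose $(q,p)\in H^{-1}(c)$ and $F(q)\le1$. Assume $y\ge0$; the other case is symmetric.

Along the ray $q+t(0,1,0)$, $t\ge0$, both $r_j$ increase. So $F\le1$ on the ray, and
$$\partial_y\Omega=(1-F)y\ge0.$$
Thus $\Omega+c\ge0$ on the whole ray. Set $v=\sqrt{2(\Omega+c)}\,e$ for a suitable constant unit vector $e$. This lifts the ray to a path in $H^{-1}(c)$ starting at $(q,p)$. The component of $(q,p)$ is therefore not compact. ∎

**Lemma 7.** *Every $X$-orbit segment $\gamma:[0,1]\to C_c$ satisfies*
$$\int_\gamma\lambda>G(\gamma(1))-G(\gamma(0)).$$

*Proof.* The function $t\mapsto\int_{\gamma|[0,t]}\lambda-G(\gamma(t))$ is continuous. Apart from finitely many collision times, its derivative is $hN$, which is nonnegative because $F\ge1$. It suffices to show that $N$ cannot vanish on a collision-free interval.

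On such an interval, $x$ would be constant, $z=0$, and $(F-1)y^2=0$. For fixed $x$ and $z$, the function $F$ is strictly decreasing in $|y|$. So $y$ could take at most three values, and would be constant by continuity. The solution would be an equilibrium, which is impossible because $c$ is regular. ∎

**Proof of Theorem 3(a).** We use the duality argument of Sullivan [S] and McDuff [McD], applied to a compact set that need not be invariant. We claim that some $g\in C^\infty(\Sigma_c)$ satisfies
$$\lambda(X)+Xg>0\quad\text{on }C_c.\tag{4}$$

Suppose not. In the Banach space $C^0(C_c)$, the affine subspace of functions $\lambda(X)+Xg$ then misses the open convex cone of strictly positive functions. By the Hahn–Banach and Riesz theorems, there is a probability measure $\nu$ on $C_c$ with
$$\int Xg\,d\nu=0\quad\text{for all }g\in C^\infty(\Sigma_c),\qquad\int\lambda(X)\,d\nu\le0.$$

Multiply $X$ by a compactly supported function equal to $1$ near $C_c$, and let $\phi_t$ be the resulting complete flow. For every smooth $g$,
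$$\frac d{dt}\int g\circ\phi_t\,d\nu=\int X(g\circ\phi_t)\,d\nu=0.$$
So $\nu$ is invariant. Its support is then invariant too, and consists of complete $X$-orbits contained in $C_c$. Invariance and Lemma 7 give
$$\int\lambda(X)\,d\nu=\int\Big(\int_0^1\lambda(X)\circ\phi_t\,dt-G\circ\phi_1+G\Big)d\nu>0.$$
This contradiction proves (4).

Since $\Sigma_c$ is a closed submanifold, $g$ extends smoothly to $M$. Then $\lambda_c=\lambda+dg$ is the required primitive. ∎

**Proof of Theorem 1(a).** For every regular $c<c_2$, Lemma 6 gives $Y_c\subset C_c$. So $\lambda_c(X)>0$ on $Y_c$. Restricting $\lambda_c$ to $M'$ gives the planar statement. ∎

## 4. Orbits of negative action

On $H^{-1}(c)$ we have
$$\lambda(X_H)=|p|^2+p_1y-p_2x=\tfrac12|p|^2+V+c.\tag{5}$$
For $c<0$ this is negative along distant, nearly circular orbits. To keep such an orbit on the prescribed level, we make it nearly polar. We close it up by using two reflections, as Howison and Meyer [HM] do for their doubly symmetric orbits.

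**Proposition 8.** *For every $\mu\in(0,1)$ and $c<0$, the level $H^{-1}(c)$ contains periodic orbits, arbitrarily far from the primaries, along which $\lambda(X_H)<0$.*

*Proof. Step 1: rescaling.* Let $E_t$ be the counterclockwise rotation by the angle $t$ about the $z$-axis. For large $R$ put $t=R^{3/2}\tau$ and $Q=R^{-1}E_tq$. With primes denoting $d/d\tau$, Hamilton's equations become
$$Q'=R^{1/2}E_tp,\qquad Q''=-\sum_jm_j\frac{Q-R^{-1}E_to_j}{|Q-R^{-1}E_to_j|^3}.$$
As $R\to\infty$, the last expression converges to $-Q/|Q|^3$ together with its $Q$-derivatives. The convergence is uniform in $\tau$ and in $|Q|\ge\frac12$.

For $w$ near $1$, take
$$Q(0)=(1,0,0),\qquad Q'(0)=\big(0,\ \beta,\ \sqrt{w^2-\beta^2}\big),$$
where
$$\beta=R^{-1/2}\Big(\frac{w^2}{2R}-V(R,0,0)-c\Big).$$
This choice of $\beta$ gives exactly $H=c$. Both $\beta$ and $\partial_w\beta$ tend to $0$.

Apply continuous dependence to the equation and to its variational equation. For $w$ near $1$ and $\tau\in[0,2]$, the pair $(Q,Q')$ converges in $C^1$, as a function of $(w,\tau)$. The limit is the Kepler solution with initial velocity $(0,0,w)$.

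*Step 2: two conditions at the endpoint.* Put $\Phi_R(w,\tau)=(Q\cdot Q',\,Q_3')$. For $w=1$ the limiting solution is $(\cos\tau,0,\sin\tau)$, so $\Phi_\infty(1,\tau)=(0,\cos\tau)$.

The radial Kepler equation is $|Q|''=w^2|Q|^{-3}-|Q|^{-2}$. Linearizing at $w=1$ gives $\partial_w|Q|=2(1-\cos\tau)$, and hence $\partial_w(Q\cdot Q')=2\sin\tau$. So $(1,\pi/2)$ is a zero of $\Phi_\infty$ with Jacobian determinant $-2$.

For all large $R$, the map $\Phi_R$ therefore has a unique zero $(w_R,\tau_R)$ in a fixed small neighbourhood of $(1,\pi/2)$. This zero depends continuously on $R$ and tends to $(1,\pi/2)$. At time $t_R=R^{3/2}\tau_R$, the corresponding solution satisfies
$$q\cdot p=0,\qquad p_3=0.$$
On $[0,t_R]$ it satisfies $|q|\ge R/2$, $|p|^2=O(1/R)$ and $V=O(1/R)$.

*Step 3: the third condition.* On this arc, for large $R$,
$$\ell:=xp_2-yp_1=\tfrac12|p|^2-V-c\ge|c|/2.$$
Since $\ell^2\le(x^2+y^2)|p|^2$, the vector $(x,y)$ never vanishes. Its polar angle $\vartheta$, normalized by $\vartheta(0)=0$, satisfies
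$$\dot\vartheta=\frac{\ell}{x^2+y^2}-1\le\frac{|p|^2}{\ell}-1\le-\frac12.$$
Thus $\vartheta(t_R)$ is continuous in $R$ and tends to $-\infty$. There are arbitrarily large $R$ with $\vartheta(t_R)\in\pi\mathbb Z$. For these $R$, the endpoint has $y=0$ and $x\neq0$. Step 2 then gives $p_1=p_3=0$ there.

*Step 4: closing the orbit.* The antisymplectic involutions
$$\rho_1(q,p)=(x,-y,-z,-p_1,p_2,p_3),\qquad\rho_2(q,p)=(x,-y,z,-p_1,p_2,-p_3)$$
preserve $H$. Our solution $\gamma$ starts in $\operatorname{Fix}\rho_1$ and reaches $\operatorname{Fix}\rho_2$ at time $t_R$. It therefore continues by
$$\gamma(-t)=\rho_1\gamma(t),\qquad\gamma(2t_R-t)=\rho_2\gamma(t).$$
Since $\rho_2\rho_1=\sigma$ is an involution, $\gamma$ has period $4t_R$.

The reflections preserve $|q|$, $|p|$ and $V$. By (5), $\lambda(X_H)=c+O(1/R)<0$ along the whole orbit. ∎

**Proof of Theorem 2.** The case $c<c_2$ was proved in §3.

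If $c\ge0$, then (5) gives $\lambda(X)\ge hV=m_1r_2+m_2r_1>0$. By continuity this bound also holds at collisions. So $\lambda$ itself is a suitable primitive.

Let $c_2<c<0$. Then $Y_c=\Sigma_c$ contains an orbit $\gamma$ from Proposition 8. It is contractible in $T^*\mathbb R^3\subset M$. Every primitive of $\omega$ on $M$ therefore has integral $\int_\gamma\lambda<0$ over $\gamma$, and cannot be positive on $X$.

Finally let $c_4<c<0$. The minimum of $\Omega$ on the plane $z=0$ is $-c_4$. So the open set $D=\{\Omega+c>0\}$, with the primaries included, contains that plane. Since $\Omega$ decreases with $|z|$, the set $D$ deformation retracts onto the plane. Hence $D\setminus\{o_1,o_2\}$ is simply connected.

The part of $H^{-1}(c)$ over $D\setminus\{o_1,o_2\}$ is its product with $S^2$, and is also simply connected. It contains $\gamma$, because $p\cdot v<0$ implies $v\ne0$. So $\gamma$ is contractible in $\Sigma_c$, and every primitive of $\omega|_{\Sigma_c}$ has negative integral over it. ∎

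**Remark.** The threshold $c_2$ does not depend on the sign convention. For $c$ slightly above $c_2$, the Lyapunov orbit near $L_2$ lies in $C_c$, so it has positive action by Lemma 7. The connected level $\Sigma_c$ then carries orbits with actions of both signs. No primitive on $M$ restricts to a contact form of either sign.

## 5. Sections at every energy

Following [MvK], we interpolate between the angle of $(p_3,z)$ and an angle defined near the collisions. The term with coefficient $\kappa$ below removes the energy restriction in their estimate at collisions.

Patch $z^2+p_3^2$ and $\xi_3^2+\eta_3^2$ by a partition of unity to get a smooth function $n\ge0$ on $\Sigma_c$. On compact sets, $n$ is comparable to the squared distance from $B_c$.

Call a smooth function *odd* if it changes sign under $\sigma$. Odd functions are $O(\sqrt n)$ on compact sets, and $X$ maps odd functions to odd functions.

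Let $a=sp_3=-\xi_3$. For odd $b$ put
$$\operatorname{Wr}(b)=a\,Xb-b\,Xa.$$
Call $b$ *admissible* if, on each compact set, $\operatorname{Wr}(b)\ge\delta n$ for some $\delta>0$. This condition is convex in $b$.

**Lemma 9.** *An admissible function exists for every regular $c$.*

*Proof.* Away from collisions,
$$\operatorname{Wr}(sz)=s^2h\,(p_3^2+Fz^2).\tag{6}$$
Thus $\operatorname{Wr}(sz)\ge0$ everywhere. On each compact set disjoint from $S_1\cup S_2$, it dominates a positive multiple of $n$.

On $\Sigma_c\cap U_j$, the functions $X\xi_3$ and $X\eta_3$ vanish along $B_c$. By Hadamard's lemma there are smooth coefficients with
$$X\xi_3=A_{11}\xi_3+A_{12}\eta_3,\qquad X\eta_3=A_{21}\xi_3+A_{22}\eta_3.$$
On $S_j$ we have $\xi_3=0$. So (2) gives $A_{12}=1/m_j$ at the points of $S_j$ where $\eta_3\ne0$, and then on all of $S_j$ by continuity.

For $b_j=\eta_3+\kappa\eta_0\xi_3$ we compute
$$\operatorname{Wr}(b_j)=A_{12}\eta_3^2+(A_{11}-A_{22})\xi_3\eta_3-(A_{21}+\kappa X\eta_0)\xi_3^2.$$
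By (2), $X\eta_0=-m_j$ on the compact set $S_j$. For large $\kappa$, this quadratic form in $(\xi_3,\eta_3)$ is therefore positive definite on $S_j$, and hence near $S_j$.

Choose $\sigma$-invariant cutoffs $\chi_j\ge0$, compactly supported in $\Sigma_c\cap U_j$ and equal to $1$ near $S_j$. Put $b_*=\chi_1b_1+\chi_2b_2$. Then $\operatorname{Wr}(b_*)\ge\delta n$ on an open neighbourhood $O$ of $S_1\cup S_2$. On the compact set $\operatorname{supp}b_*\setminus O$ there are positive constants $C$ and $\delta'$ with
$$|\operatorname{Wr}(b_*)|\le Cn,\qquad\operatorname{Wr}(sz)\ge\delta'n.$$
Together with (6), this shows that
$$b=sz+\varepsilon b_*\tag{7}$$
is admissible for $0<\varepsilon<\delta'/C$. ∎

**Proof of Theorem 3(b).** Let $b$ be admissible and put $\Theta=a+ib$. On each compact set,
$$\delta n\le\operatorname{Wr}(b)\le|\Theta|\,|X\Theta|\le C|\Theta|\sqrt n.$$
So $|\Theta|^2$ is comparable to $n$ there. It follows that $\Theta^{-1}(0)=B_c$, and that $d\Theta$ is an isomorphism on each normal plane to $B_c$.

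For $\theta=\arg\Theta$ and every compact $A\subset\Sigma_c$ we obtain
$$X\theta=\operatorname{Wr}(b)/|\Theta|^2\ge\delta_A>0\quad\text{on }A\setminus B_c.\tag{8}$$

Consider a maximal nonplanar forward half-orbit along which $|q|$ does not tend to infinity. By properness of $q$, it returns to a fixed compact set at times tending to the end of its interval of existence. It therefore exists for all positive times, and spends infinite total time in a compact neighbourhood of that set. By (8), the increasing lift of $\theta$ tends to $+\infty$. The backward case is the same. ∎

## 6. Proof of Theorem 1(b)–(d)

Let $c_1<c<c_2$ and $\alpha=\lambda_c|_{Y_c}$. Let $\Theta=a+ib$, with $b$ as in (7).

### The open book

The manifold $Y_c$ is closed, $0$ is a regular value of $\Theta$, and $\theta$ is a submersion off $B$. So $\theta$ defines an open book with binding $B$. By (8), every page is a global hypersurface of section, with bounded return time.

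The kernel of $d\alpha$ is spanned by $X$, which is positively transverse to the open pages. So $d\alpha$ is a positive symplectic form on them. For a closed page $P$, Stokes' theorem gives
$$\int_{\partial P}\alpha\wedge d\alpha=\int_P(d\alpha)^2>0.$$
Since $B$ is connected and $\alpha|_B$ is contact, $\alpha|_B$ is positive for the boundary orientation. Hence $\alpha$ is a Giroux form. This argument applies to any primitive that is positive on $X$ and to any admissible $b$.

### Its abstract type

We use the following result of Moreno and van Koert [MvK, §§6, 9, 10].

> For $c'\in(c_1,c_1+\epsilon(\mu))$, the level $Y_{c'}$ is of contact type, and its contact form is a Giroux form for an open book of type (1).

Their open book is $\arg(\xi_3+ib')$, where $b'=sz+\sum_j\chi_j'\eta_3$ for suitable cutoffs $\chi'_j$ near the collision spheres. Their first order estimates say that $b'$ is admissible on $Y_{c'}$. With the circle oriented by the flow, their open book is thus $\arg(a+ib')$, up to a rotation of the circle.

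Choose such a $c'<c$. For $e\in[c',c]$, the sets $Y_e$ are the regular zero sets of $K_e$ over a fixed small neighbourhood of $q(Y_c)$. They form a smooth family of closed manifolds. Identify them with one another $\sigma$-equivariantly.

Consider pairs $(\alpha_e,b_e)$, where $\alpha_e$ is a primitive of $\omega|_{Y_e}$ that is positive on $X$, and $b_e$ is admissible on $Y_e$. By Theorem 1(a) and Lemma 9, such pairs exist for **every** $e\in[c',c]$. For each $e$ they form a convex set.

A pair at $e_0$ also extends to nearby $e$. For the form, take $\alpha_{e_0}+\lambda|_{Y_e}-\lambda|_{Y_{e_0}}$. For the function, keep $b_{e_0}$; the quantity $\operatorname{Wr}(b_{e_0})$ changes by only $O(|e-e_0|\,n)$. A partition of unity in $e$ now gives a smooth path of pairs from that of [MvK] to ours.

The corresponding open books are isotopic. Indeed, we can choose vector fields $Z_e$ with $d\Theta_e(Z_e)=-\partial_e\Theta_e$ near the binding and $d\theta_e(Z_e)=-\partial_e\theta_e$ off the binding. Their flow carries pages to pages.

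Pulling back by this flow gives a path of Giroux forms for one fixed open book. Its abstract type is unchanged along the path, and Gray's theorem identifies the contact structures. This proves (1), and hence (b).

### The return map

As in [MvK, §8], we blow up the binding. Choose a tubular neighbourhood $B\times\mathbb D^2$ in which $\Theta$ is the second projection. Since $X$ is tangent to $B$, we have $X\Theta=A\Theta$ for a smooth real $2\times2$ matrix function $A$. In polar coordinates $\Theta=\varrho e^{i\theta}$,
$$X\varrho=\varrho\,\langle Ae^{i\theta},e^{i\theta}\rangle,\qquad X\theta=\langle Ae^{i\theta},ie^{i\theta}\rangle.$$

Let $\widehat Y$ be the compact manifold obtained by replacing $B$ with the boundary $B\times S^1=\{\varrho=0\}$. These formulas show that $X$ lifts smoothly to $\widehat Y$ and is tangent to its boundary. The fibres of $\theta:\widehat Y\to S^1$ are the closed pages. By (8), $X\theta>0$ on all of $\widehat Y$, including the boundary.

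The time-$2\pi$ map of $X/(X\theta)$ is therefore a diffeomorphism $f$ of the closed page that extends the return map. The Reeb return time $T$ is the integral of the smooth positive function $\alpha(X)/(X\theta)$ along this flow. So $T$ is smooth and positive.

If $\varphi_t$ is the Reeb flow, then $f(\zeta)=\varphi_{T(\zeta)}(\zeta)$. Since $\varphi_t^*\alpha=\alpha$, we get $f^*\alpha=\alpha+dT$ on the page. This proves (c).

### The page

Let $W$ be the part of $\{K_c\le0\}$ lying over the bounded component $q(Y_c)$ of the Hill region $\{\Omega+c\ge0\}$. It is compact by §2, and its boundary is $Y_c$. Put $W'=W\cap M'$.

The Liouville field $Z$ of $\lambda_c|_{M'}$ satisfies $dK_c(Z)=\lambda_c(X)>0$ along $\partial W'=B$. So $W'$ is a Liouville domain.

On $\{a=0\}\cap U_j$ we have $z=s\eta_3$. So on $Y_c\cap\{a=0\}$, formula (7) gives $b=(s^2+\varepsilon\chi_j)\eta_3$ in $U_j$, and $b=sz$ elsewhere. The closed page $P=Y_c\cap\{a=0,\ b\ge0\}$ thus consists of the noncollision points with $p_3=0$ and $z\ge0$, together with the hemispheres $S_j\cap\{\eta_3\ge0\}$.

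On the hypersurface $\{a=0\}\subset M$, define a map $\Pi$ to $M'$ by setting $z=0$, or $\eta_3=0$ in $U_j$. These definitions agree, because for $p_3=0$ the coordinates $\xi,\eta_0,\eta_1,\eta_2$ do not depend on $z$. The map $\Pi$ is smooth, and $\Pi^*\lambda=\lambda$ on $\{a=0\}$.

The fibres of $\Pi$ are lines. On a line with finite $p$, the function $H$ is even in $z$ and strictly increasing in $|z|$, with the value $-\infty$ at a primary. On a line in $\{s=0\}$, we have $K_c=|\eta|-m_j$.

Consequently, a line meets $W$ exactly when its point in $M'$ belongs to $W'$. In that case it meets $W$ in a compact symmetric interval, possibly a point. The endpoints are the only points of this interval on $Y_c$, and the upper endpoint is its unique point on $P$.

So $\Pi:P\to W'$ is a continuous bijection of compact Hausdorff spaces, and it is the identity on $B$. On the interior it pulls $\omega$ back to the symplectic form $d\alpha|_P$. It is therefore a local diffeomorphism there, and hence a symplectomorphism. This proves (d). ∎

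## 7. Proof of Corollary 4

(a) Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu proved two results about Reeb flows on a closed connected three-manifold, with no nondegeneracy assumption.

- If the contact structure has torsion first Chern class, there are either two or infinitely many simple periodic orbits [CHHL2].
- If there are exactly two, the manifold is $S^3$ or a lens space [CHHL1].

By Theorem 1(a), the flow on $B\cong\mathbb RP^3\#\mathbb RP^3$ is a reparametrized Reeb flow. The group $H^2(B;\mathbb Z)$ is finite, so the first result applies. The group $\pi_1(B)=\mathbb Z_2*\mathbb Z_2$ is infinite, so the second excludes the case of two orbits.

(b) This is the usual consequence of the contact condition; compare [CJK]. Let $T(c)$ be the $X$-period of $\gamma_c$, and let $\mathcal A(c)=\int_{\gamma_c}\lambda$.

A primitive $\lambda_c=\lambda+dg$ remains positive on $X$ along $Y_e$ for $e$ near $c$. By compactness of the closed energy interval, $\mathcal A(c)\ge\delta T(c)$ for a uniform $\delta>0$.

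Differentiating $K_c(\gamma_c)=0$ gives $dK_c(\partial_c\gamma_c)=h$. Therefore
$$\mathcal A'(c)=\int_0^{T(c)}\omega(\partial_c\gamma_c,X)\,dt=\int_0^{T(c)}h\,dt.$$
Since $h$ is uniformly bounded on these levels, $0\le\mathcal A'\le C\mathcal A$. By Gronwall's inequality, $\mathcal A$ is bounded, and hence so is $T$. ∎
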